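\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\codim}{\operatorname{codim}}

\title{Cubic forms over $p$-adic curves and two-dimensional local domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every cubic form in $28$ variables over a finite extension of $\Q_p(t)$, or of the fraction field of $\Z_p[[t]]$, has a nontrivial zero. This holds for all primes $p$, and the bound is sharp. The proof combines patching with constructions of rational points from tangent lines and twisted cubics.
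\end{abstract}

\maketitle

\section*{Introduction}

We study zeros of cubic forms over function fields of $p$-adic curves, and over fraction fields of two-dimensional local domains such as $\Z_p[[t]]$. For a field $F$, let $u_d(F)$ be the largest number of variables in an anisotropic form of degree $d$ over $F$, that is, a form with no nontrivial zero. The analogy with $\mathbb F_p((s))(t)$ suggests that $u_2(F)=8$ and $u_3(F)=27$ for the fields considered here.

For a $p$-adic field $k$ it is classical that $u_2(k)=4$, and the equality $u_3(k)=9$ is due to Dem'yanov \cite{Dem} and Lewis \cite{Lew}. Over function fields the quadratic case is also understood. Parimala and Suresh \cite{PS} proved that $u_2=8$ for function fields of $p$-adic curves with $p$ odd. Harbater, Hartmann and Krashen \cite{HHK} gave a proof by patching, which covers $\Frac(\Z_p[[t]])$ as well. Leep \cite{Lee}, using work of Heath-Brown \cite{HB1}, treated all primes and all transcendence degrees.

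The cubic analogue was raised by Heath-Brown at the end of \cite{HB2}. He observed that a suitable theorem on systems of $p$-adic cubic forms would give $u_3(\Q_p(t_1,\dots,t_m))=3^{m+2}$. That approach needs a bound for systems of $r$ forms which is linear in $r$, while the recent bound of Dietmann and Wooley \cite{DW} is quadratic. For diagonal forms over function fields of $p$-adic curves, see \cite{Pum}.

We determine $u_3$ for both kinds of fields, with no restriction on $p$ or on the singularities of the form (Theorem~\ref{main} and Corollary~\ref{cor}).

\begin{introthm}\label{thmlocal}
Let $R$ be a two-dimensional excellent henselian local domain with finite residue field, whose fraction field $F$ has characteristic zero. Then $u_3(F)=27$.
\end{introthm}

\begin{introthm}\label{thmcurve}
Let $F$ be the function field of a curve over a $p$-adic field. Then $u_3(F)=27$.
\end{introthm}

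Theorem~\ref{thmcurve} settles the case $m=1$ of the problem above. A quadratic form over $\Z_p[[t]]$ can be diagonalized over the fraction field, and then given polynomial coefficients by Weierstrass preparation. Cubic forms have moduli, so this reduction is not available for Theorem~\ref{thmlocal}. We prove the two theorems together.

The method is patching over fields \cite{HH,HHK}, in the analytic form due to Mehmeti \cite{Meh}. In those papers local points are matched by a rational group acting transitively. Here the role of the group is played by the tangent construction on a cubic hypersurface. Several ingredients have earlier sources. The tangent construction underlies \cite{Kol}, and it was applied to $R$-equivalence and weak approximation in \cite{Mad,SJ}. Descent of approximation along a quadratic extension appears in \cite{Tia}. Lowering the degree of a point by a rational curve goes back to Coray \cite{Cor}. Kempf's theorem is applied to anisotropic cubic forms in \cite{DW}. The step that yields the sharp bound writes the discrepancy between two local points as a norm from an unramified cubic extension, on a suitable plane section, and then removes it with a twisted cubic.

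Section~\ref{sec:patch} describes the patching setup, and Section~\ref{sec:local} treats forms over the completions that occur in it. Section~\ref{sec:geom} contains the geometry of cubic hypersurfaces that we need. In Section~\ref{sec:approx} we match points on different patches approximately. Section~\ref{sec:main} makes the match exact and proves the theorems.

\section{A setup for patching}\label{sec:patch}

Let $F_0$ be either $\Q_p(t)$ or $\Frac(\Z_p[[t]])$, and let $\P$ be the Berkovich projective line over $\Q_p$. Put $\mc D=\P$ in the first case, and let $\mc D$ be the open unit disc in the second. For $\xi\in\mc D$, the field $\mc M_\xi$ of germs of meromorphic functions contains $F_0$ and is henselian \cite[Theorems 2.1.5 and 2.3.3]{Ber}. If $\xi$ is a rigid point, the valuation is the order of vanishing, and the completion $\wh{\mc M}_\xi$ is a Laurent series field over a $p$-adic field. Otherwise $\wh{\mc M}_\xi=\mc H(\xi)$ is the completion of $\Q_p(t)$ at an absolute value extending the $p$-adic one.

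A \emph{completed function field} will mean a finite extension of $\mc H(\xi)$ for a non-rigid point $\xi$. By Krasner's lemma, it contains a function field in one variable over $\Q_p$ as a dense subfield. Its residue field is finite if $\xi$ has type~3.

When $F_0=\Frac(\Z_p[[t]])$ we also use the $p$-adic completion $\mc E$ of $F_0$, whose residue field is $\mathbb F_p((t))$. Let $\mc B_r$ be the ring of bounded analytic functions on $r\le |t|<1$. Then $\mc E^\dagger=\bigcup_{r<1}\mc B_r$ is a henselian field with completion $\mc E$ \cite[\S15.1]{Ked}.

\begin{Def}
A \emph{patching triple} for a field $F\supseteq\Q_p$ consists of $F$-algebras $L_1,L_2\subseteq\E$ with the following properties.
\begin{enumerate}[(i)]
\item $\E$ is a finite product of completed function fields with finite residue fields, and $F$ is dense in $\E$.
\item $L_1$ and $L_2$ are finite products of fields, and $L_1\cap L_2=F$.
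\item There are $\Q_p$-Banach spaces $B_i\subseteq L_i$, continuously embedded in $\E$, with $B_1+B_2=\E$.
\end{enumerate}
\end{Def}

\begin{prop}\label{cover}
Let $F/F_0$ be finite, and let $Y$ be a smooth quasi-projective $F$-variety. Suppose that $Y(F\otimes_{F_0}\wh{\mc M}_\xi)\ne\emptyset$ for all $\xi\in\mc D$. If $F_0=\Frac(\Z_p[[t]])$, suppose also that $Y(F\otimes_{F_0}\mc E)\neq\emptyset$. Then there is a patching triple for $F$ with $Y(L_1)\ne\emptyset$ and $Y(L_2)\ne\emptyset$.
\end{prop}

\begin{proof}
Tensoring a patching triple for $F_0$ with $F$ gives one for $F$. So by Weil restriction we may assume that $F=F_0$. By Hensel's lemma $Y(\mc M_\xi)\neq\emptyset$, and thus $Y$ has a meromorphic point on a connected open neighborhood $N_\xi\subseteq\mc D$ of each $\xi$.

By \cite[\S2]{Meh}, any open cover of $\P$ is refined by a finite cover by connected affinoid domains, none contained in another, which meet each other only in boundary points of type~3. Such a point has two branches, and $\P$ is uniquely path connected. The intersection graph is therefore a tree, and the domains can be sorted into two families of disjoint ones. Let $U_1,U_2$ be the unions of these families. Then $S=U_1\cap U_2$ is a finite set of points of type~3, which meets every component of each $U_i$. Put
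\[
\E=\prod_{\eta\in S}\mc H(\eta),\qquad L_i=\mc M(U_i),\qquad B_i=\mc O(U_i).
\]
We have $L_1\cap L_2=\mc M(\P)=\Q_p(t)$, and this field is dense in $\E$ by weak approximation. Also $B_1+B_2=\E$, since $H^1(\P,\mc O)=0$. Applied to the cover $(N_\xi)$, this proves the result for $F_0=\Q_p(t)$.

In the second case, Hensel's lemma gives $Y(\Frac(\mc B_{r_0}))\neq\emptyset$ for some $r_0<1$. Take $r_1\in(r_0,1)$, and apply the construction to the cover by the $N_\xi$ and $\{|t|>r_1\}$. Choose $r\in(r_0,r_1)$ such that the boundary point $\eta_r$ of $D_r=\{|t|\le r\}$ has type~3 and is not in $S$; say $\eta_r\in U_1$. Replace $U_1$ by $U_1\cap D_r$, and $U_2$ by $(U_2\cap D_r)\sqcup\{|t|\ge r\}$. Define $\E$, $L_i$, $B_i$ as before, but enlarge the factor $\mc M(\{|t|\ge r\})$ of $L_2$ to $\Frac(\mc B_r)\subseteq\mc H(\eta_r)$. Then $F_0\subseteq L_i$ and $Y(L_i)\neq\emptyset$. An element of $L_1\cap L_2$ is meromorphic on $\mc D$. It is analytic and bounded near the boundary, because $\mc E^\dagger$ is a field. So it has finitely many poles, and its product with a suitable nonzero polynomial lies in $\Z_p[[t]]$. Hence $L_1\cap L_2=F_0$.
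\end{proof}

The next lemma is a variant of \cite[Theorem 2.5]{HHK}, and it is proved by the same kind of successive approximation. We give $\E^n$ the maximum norm.

\begin{lem}\label{cartan}
Let $(L_1,L_2,\E)$ be a patching triple for $F$. Let $g\colon\E^n\times\E^m\to\E^l$ be a polynomial map whose derivative $J$ in the second variable is surjective at $(z,a)$. Let $\mc U$ be a neighborhood of $a$. If $x_1,x_2\in\E^n$ are close enough to $z$, there are $a_i\in L_i^m\cap\mc U$ with $g(x_1,a_1)=g(x_2,a_2)$.
\end{lem}

\begin{proof}
By the open mapping theorem there is $c\ge1$ such that each $e\in\E^l$ can be written as $b_1-b_2$, with $b_i\in B_i^l$ and $\|b_i\|\le c|e|$. We may assume that $|b|\le c\|b\|$ on $B_i^l$. Put $\epsilon=1/(2c^2)$, and choose a matrix $M$ over $F$ with $|JM-1|<\epsilon$. There is $\delta>0$ such that $b\mapsto g(x,a'+Mb)-b$ is $\epsilon$-Lipschitz on $|b|\le\delta$, for all $(x,a')$ near $(z,a)$. Fix such an $a'\in F^m$ in the interior of $\mc U$, and set
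\[
e(b_1,b_2)=g(x_1,a'+Mb_1)-g(x_2,a'+Mb_2).
\]
Start from $(b_1,b_2)=(0,0)$. At each step write $-e(b_1,b_2)=b_1'-b_2'$ as above, and replace $b_i$ by $b_i+b_i'$. If $c^2|e(0,0)|\le\delta$, each step at least halves $|e|$. The process then converges in $B_1^l\times B_2^l$ to a zero of $e$ with $|b_i|\le c^2|e(0,0)|$. Since $e(0,0)\to0$ as $x_1,x_2\to z$, we can take $a_i=a'+Mb_i$.
\end{proof}

\section{Forms over completed function fields}\label{sec:local}

If $K$ is a complete discretely valued field with residue field $\kappa$, then $u_3(K)=3u_3(\kappa)$, in every characteristic \cite{Spr}. A completed function field need not be discretely valued, and it may have defect. We handle all such fields at once, by combining the norm used in \cite{Spr} with a dimension count in the style of Tsen and Lang. When $E$ has finite residue field, $E_3$ denotes its unramified cubic extension.

\begin{prop}\label{local}
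Let $E$ be a completed function field.
\begin{enumerate}[(a)]
\item We have $u_2(E)\le 8$ and $u_3(E)\le27$.
\item If the residue field is finite, every cubic form over $E$ in at least $10$ variables is isotropic over $E_3$.
\item If the residue field is finite, every anisotropic cubic form over $E$ in at least $25$ variables takes a value of absolute value $1$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $f$ be an anisotropic form of degree $d\in\{2,3\}$ on $E^n$, and put $\|v\|=|f(v)|^{1/d}$. For independent $v,w$ the polynomial $f(v+\lambda w)$ has no root in $E$. It is therefore irreducible, and its roots all have the same absolute value. So the coefficient of $\lambda^i$ has absolute value at most $\|v\|^{d-i}\|w\|^i$. Hence $\|\cdot\|$ is an ultrametric norm, and
\begin{equation}\label{eq:lead}
|f(v+w)-f(v)|<\|v\|^d\quad\text{if }\|w\|<\|v\|.
\end{equation}
Moreover, if all $\|e_i\|\le\gamma$, the coefficients of $f(\sum\lambda_ie_i)$ have absolute value at most $\gamma^d$. We have just seen this for monomials in at most two variables, and for $\lambda_i\lambda_j\lambda_k$ it follows by evaluating at $e_i+e_j+e_k$.

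All norms on $E^n$ are equivalent, so anisotropy is an open condition on $f$. We may thus assume that the coefficients of $f$ lie in a dense subfield which is the function field of a curve over a $p$-adic field $k$. Let $\mathbb F_q$ be the residue field of $k$. For a finite-dimensional normed $k$-space $U$ and $\gamma>0$, consider the $\mathbb F_q$-space $U_\gamma=\{\|u\|\le\gamma\}/\{\|u\|<\gamma\}$. Since $U$ has an orthogonal basis,
\[
\dim_kU=\sum_{\gamma\in\mathbb R_{>0}/|k^\times|}\dim U_\gamma .
\]

Let $D>0$ be a divisor on the curve that bounds the poles of the coefficients of $f$. Take $U=H^0(mD)^n\subseteq E^n$ and $W=H^0((dm+1)D)\subseteq E$. Then $f$ induces a map $U_\gamma\to W_{\gamma^d}$, given by forms of degree $d$ over $\mathbb F_q$ with no common nontrivial zero. By Chevalley's theorem, $\dim U_\gamma\le d\dim W_{\gamma^d}$. The map $\gamma\mapsto\gamma^d$ is $d$-to-one on $\mathbb R_{>0}/|k^\times|$, so $\dim U\le d^2\dim W$. Letting $m\to\infty$ and using Riemann--Roch gives $n\le d^3$.

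(b) Suppose that the cubic form $f$ is anisotropic over $E_3$; this is again an open condition. Anisotropy of cubic forms is preserved by quadratic extensions. So if $p=2$ we may adjoin a cube root of unity to $k$ and $E$, and in all cases we may assume that $q\ge3$.

Let $v,w$ be independent with $\|v\|=\|w\|$. The reduction of the monic integral polynomial $f(v+\lambda w)/f(w)$ is not irreducible, since otherwise Hensel's lemma would give a root in $E_3$. So the reduction has a root, and $\|v-cw\|<\|v\|$ for some unit $c$ of $E$. By \eqref{eq:lead}, $f(v)/f(w)$ has the same residue as $c^3$. It follows that $U_\gamma\to W_{\gamma^3}$ is at most three-to-one. Thus $|U_\gamma|-1\le3(|W_{\gamma^3}|-1)$, which gives $\dim U_\gamma\le\dim W_{\gamma^3}$. Now $\dim U\le3\dim W$, and so $n\le9$.

(c) If $f$ takes no such value, then $|f(v)|\notin|E^\times|^3$ for all $v$. The nonzero values of the norm form of $E_3/E$ have absolute value in $|E^\times|^3$. The direct sum of the two forms is then anisotropic, and (a) gives $n\le24$.
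\end{proof}

\section{Cubic hypersurfaces without rational points}\label{sec:geom}

In this section and the next, $F$ is a field of characteristic zero and $f$ is an anisotropic cubic form on $V=F^{28}$. Let $X\subset\P(V)$ be its zero locus, and let $\wh X\subset V$ be the affine cone. We use the same letter for a point and for a vector representing it. Let $T$ be the symmetric trilinear form with $f(v)=T(v,v,v)$, and put $\ell_x=T(x,x,\cdot)$. For a smooth point $x$ of $X$, over any extension of $F$, put
\[
H_x=\ker\ell_x,\qquad S_x=X\cap\P(H_x),\qquad q_x(v)=T(x,v,v)\quad(v\in H_x).
\]
The radical $R_x\subseteq H_x$ of the quadratic form $q_x$ contains $x$.

\begin{lem}\label{kempf}
Let $R,K$ be subspaces of $V$ over an extension of $F$, with $T(R,K,K)=0$. Then $\dim R\le2\codim K$.
\end{lem}

\begin{proof}
Choose a basis $(e_i)$ containing bases of $R$ and $K$. Let $r_i$ be $0$ or $1$ according as $e_i\in R$ or not. Define $k_i$ in the same way from $K$, and put $w_i=r_i+2k_i$. If $T(e_i,e_j,e_l)\neq0$, then $r_i+k_j+k_l\ge1$. Summing over cyclic permutations gives $w_i+w_j+w_l\ge3$. If $\dim R>2\codim K$, the mean of the $w_i$ is less than $1$, and so $f$ is unstable under $\mathrm{SL}(V)$.

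By Kempf's theorem \cite{Kem}, an unstable vector over a perfect field is destabilized by a one-parameter subgroup defined over that field. So there is an $F$-basis of $V$, with weights summing to zero, such that $T$ vanishes on every triple of total weight at most zero. A basis vector of least weight is then a zero of $f$, a contradiction.
\end{proof}

Taking $K=V$ shows that $T(v,\cdot,\cdot)\ne0$ for $v\neq0$. Taking $R=K$ shows that $\wh X$ contains no linear space of codimension at most $9$ in $V$. In particular $X$ and all the $S_x$ are geometrically integral cubics. The singular locus of $X$ has codimension at least two, since an integral cubic that is singular in codimension one is singular along a linear space of that dimension.

Define
\[
\tau(x,v)=f(v)\,x-3T(x,v,v)\,v .
\]
If $f(x)=\ell_x(v)=0$, then $\tau(x,v)\in\wh X$; it is the residual point on the tangent line. Put
\[
\tau_1(x;e,w)=\tau\bigl(x,\ell_x(e)w-\ell_x(w)e\bigr),\qquad
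\psi(x;e,w,e',w')=\tau_1\bigl(\tau_1(x;e,w);e',w'\bigr).
\]
Thus $\psi$ is a polynomial map over $F$ that sends $\wh X\times V^4$ to $\wh X$.

\begin{prop}\label{general}
There is a dense open subvariety $X^\circ\subseteq X^{\sm}$ whose geometric points $x$ satisfy:
\begin{enumerate}[(a)]
\item $T(R_x,R_x,H_x)=0$, and $q_x$ has rank at least $13$;
\item $T(v,H_x,H_x)\neq0$ for all $v\ne0$;
\item $\psi(x;\cdot)\colon V^4\to\wh X$ is dominant.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The differential of the Gauss map $x\mapsto H_x$ has kernel $R_x/\langle x\rangle$. In characteristic zero the general fiber of this map is open in a linear space, by biduality, and by generic smoothness this space is $\P(R_x)$. So $\ell_r$ vanishes on $H_x$ for all $r\in R_x$. Lemma~\ref{kempf} now gives $27\le2\codim R_x$, that is, $\dim R_x\le14$.

(b) Let $\Sigma$ be the cone of all $v$ such that $T(v,\cdot,\cdot)$ has rank at most $2$. Let $v$ be a general point of a component of $\Sigma$, with tangent space $R$, and let $K$ be the kernel of $T(v,\cdot,\cdot)$. The rank is locally constant on the component, so $T(R,K,K)=0$. Hence $\dim\Sigma\le4$. If $v\ne0$ and $T(v,H_x,H_x)=0$, then $v\in\Sigma$, and $\ell_x$ divides the nonzero quadratic form $T(v,\cdot,\cdot)$. By (a), the hyperplanes $H_x$ form a family of dimension at least $13$, so this does not happen for general $x$.

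(c) Let $X^\circ$ be a dense open subvariety on which (a) and (b) hold, and let $x\in X^\circ$. For $v$ in the cone over $S_x$ we have $\tau(x,v)=-3q_x(v)v$, so $\tau_1(x;\cdot)$ dominates that cone. Since $x\in S_x$, a general point $y$ of $S_x$ lies in $X^\circ$. The closure of the image of $\psi(x;\cdot)$ is therefore the cone over an irreducible variety $Z\subseteq X$ that contains $S_y$ for all such $y$. In particular $S_x\subseteq Z$. If $Z\ne X$, then $S_y=Z=S_x$. This gives $q_x(y)=\ell_y(x)=0$ for general $y\in S_x$, which is false.
\end{proof}

Let $C$ be a smooth plane section of $X$, and let $h$ be the class of a line on $C$. For $u\in C$ let $\sigma(u)$ be the residual point on the tangent line, so that $\sigma(u)\sim h-2u$. If $u$ is a flex then $\sigma(u)=u$. Otherwise
\begin{equation}\label{eq:sigma}
\ell_u(\sigma(u))=0\quad\text{and}\quad\ell_{\sigma(u)}(u)\neq0 .
\end{equation}

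We next use a twisted cubic to produce a rational point from a rational point and a point of degree three (compare \cite{Cor}). Let $c(s)=(s-s_1)(s-s_2)(s-s_3)$ be separable, let $u\in X$, and let $P=(P_1,P_2,P_3)\in X^3$. Suppose that the linear system
\begin{equation}\label{eq:system}
\ell_{P_i}(u)+\sum_{j\neq i}\frac{\ell_{P_i}(P_j)}{s_i-s_j}\,\lambda_j=0\qquad(i=1,2,3)
\end{equation}
has a unique solution, and put
\[
\Gamma(s)=c(s)\Bigl(u+\sum_{i=1}^3\frac{\lambda_iP_i}{s-s_i}\Bigr).
\]
The polynomial $f(\Gamma(s))$ has degree at most $8$, and by \eqref{eq:system} it vanishes twice at each $s_i$. So it equals $c(s)^2\rho(s)$ with $\deg\rho\le2$. We call $(c,u,P)$ \emph{nondegenerate} if in addition $\rho$ has two distinct roots, and the values of $\Gamma$ at these roots span a projective line not contained in $X$. We then let $\Phi_c(u,P)$ be the third point of $X$ on that line.

Nondegeneracy is an open condition, and $\Phi$ is a morphism on this open set, symmetric in the pairs $(s_i,P_i)$. So if $L$ is a finite product of extension fields of $F$, and $c\in L[s]$, $u\in X(L)$, $P\in X(L[s]/(c))$ form a nondegenerate triple, then $\Phi_c(u,P)\in X(L)$.

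\begin{lem}\label{twisted}
Let $C$ be a smooth plane section of $X$ over an algebraically closed field, and let $u\in C$. For each $P$ in a dense open subset of $C^3$, the triple $(c,u,P)$ is nondegenerate for general $(s_1,s_2,s_3)$. The point $\Phi_c(u,P)$ then lies on $C$, and
\[
\Phi_c(u,P)\sim u+2(P_1+P_2+P_3)-2h .
\]
\end{lem}

\begin{proof}
Assume that the $P_i$ are not collinear, that $\ell_{P_i}(u)\ne0$ and $\ell_{P_i}(P_j)\neq0$ for $i\neq j$, and that $2\sum P_i\not\sim2h$. The last condition implies that no smooth conic is tangent to $C$ at all three points.

A nonzero solution of the homogeneous part of \eqref{eq:system} would have all $\lambda_i\neq0$, and $c(s)\sum\lambda_iP_i/(s-s_i)$ would parametrize such a conic. So \eqref{eq:system} has a unique solution. If $\lambda_3=0$, the first two equations determine $\lambda_1,\lambda_2$ independently of $s_3$, and the third fails for general $s_3$. Thus all $\lambda_i$ are nonzero for general $(s_i)$. Then $\Gamma$ has no zero $s_0$, since $\Gamma(s)/(s-s_0)$ would again parametrize such a conic.

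It follows that $\Gamma$ maps the projective line birationally onto a singular plane cubic $C'$, with $\infty\mapsto u$. This cubic cuts out $u+2\sum P_i+Z$ on $C$, where $Z$ is the image of the zeros of $\rho$, viewed as a binary quadratic form. For a given $Z$, the cubics cutting out this divisor lie in one pencil through $C$, and that pencil has finitely many singular members. Each of these arises from only finitely many cross-ratios of $(s_1,s_2,s_3,\infty)$. Finally, only finitely many divisors in $|3h-u-2\sum P_i|$ are nonreduced or contain $u$. So for general $(s_i)$ the divisor $Z$ consists of two distinct points other than $u$. The triple is then nondegenerate, and $\Phi_c(u,P)\sim h-Z$.
\end{proof}

\section{Approximation on the patches}\label{sec:approx}

Let $\E=\prod E_j$ be an $F$-algebra which is a finite product of completed function fields. Let $L\subseteq\E$ be a dense $F$-subalgebra which is a finite product of fields. Define
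\[
A(L)=\text{the closure of $X^\circ(L)$ in $X^{\sm}(\E)$.}
\]
Conditions on $\E$-points, including inequalities, are meant in each factor. We use freely that a nonempty open set of $E_j$-points on a smooth geometrically irreducible variety is Zariski dense.

Suppose that $\E'=\E[\vartheta]$ is an \'etale $\E$-algebra of constant degree. By continuity of roots, we can move $\vartheta$ slightly so that its characteristic polynomial has coefficients in $L$. Then $L'=L[\vartheta]\subseteq\E'$ is a pair of the same kind, and $A(L)\subseteq A(L')$. We say that $L'$ \emph{approximates} $\E'$.

\begin{lem}\label{tangent}
Let $x\in A(L)$ and $z\in X^{\sm}(\E)$. Suppose that for each $j$, either $z_j=x_j$, or $z_j\in H_{x_j}$ and $H_{z_j}\neq H_{x_j}$. Then $z\in A(L)$. Moreover $A(L)$ has nonempty interior.
\end{lem}

\begin{proof}
Take $x'\in X^\circ(L)$ close to $x$. For the first assertion it suffices to find, for each $j$, a vector $v_j\in H_{x'_j}$ such that $\tau(x_j',v_j)$ is a point of $X^\circ$ close to $z_j$. Indeed, the resulting $\E$-point is a limit of points $\tau_1(x';e,w)$ with $e,w\in V\otimes L$.

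Suppose that $z_j=x_j$. The form $q_{x'_j}$ has rank greater than $8$, so by Proposition~\ref{local}(a) its zeros over $E_j$ are Zariski dense in its quadric. Choose such a zero $v_j$ with $f(v_j)\neq0$. Then $\tau(x_j',v_j)=f(v_j)x_j'$.

In the other case $\ell_{x_j}$ and $\ell_{z_j}$ are independent. By the implicit function theorem, $S_{x'_j}$ has a smooth $E_j$-point near $z_j$. Choose a point $v_j$ of $S_{x_j'}\cap X^\circ$ near it with $q_{x_j'}(v_j)\neq0$. Then $\tau(x_j',v_j)$ is a nonzero multiple of $v_j$.

For the second assertion, Proposition~\ref{general}(c) shows that $\psi(x';\cdot)$ is submersive at some $\E$-point, with value in $X^\circ$. The image of a small neighborhood of that point is open and lies in $A(L)$.
\end{proof}

By \eqref{eq:sigma}, the set $A(L)$ is stable under applying $\sigma$ on smooth plane sections. The number of applications may differ from one factor to another.

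\begin{lem}\label{quadratic}
Let $L'=L[\sqrt\delta]$ approximate a quadratic \'etale $\E$-algebra. Suppose that $y\in X^{\sm}(\E)$ is an interior point of $A(L')$. If $z\in X^\circ(\E)$ satisfies $\ell_y(z)=0$ and $\ell_z(y)\ne0$, then $z$ is an interior point of $A(L)$.
\end{lem}

\begin{proof}
Choose an analytic arc $y(\epsilon)=y+\epsilon z+\cdots$ in $\wh X$ over $\E$. For a $p$-adically small $\epsilon\in\Q^\times$, write $y(\epsilon\sqrt\delta)=a+\epsilon\sqrt\delta\,b$ with $a,b\in V\otimes\E$. Then $(a,b)\to(y,z)$ as $\epsilon\to0$. The point $y(\epsilon\sqrt\delta)$ lies in $A(L')$, so there are $a',b'\in V\otimes L$, arbitrarily close to $a,b$, with $f(a'+\epsilon\sqrt\delta\,b')=0$. Comparing coefficients gives
\[
f(\alpha a'+\beta b')=(\beta^2-\epsilon^2\delta\alpha^2)\bigl(3T(a',b',b')\alpha+f(b')\beta\bigr).
\]
Hence $\tau(a',b')\in\wh X(L)$. This vector is close to $\tau(y,z)=-3\ell_z(y)z$, and so $z\in A(L)$.

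The linear forms $\ell_y$ and $T(y,z,\cdot)$ are independent, as one sees by evaluating at $z$. So for each $z'\in X(\E)$ near $z$ there is $y'\in X(\E)$ near $y$ with $\ell_{y'}(z')=0$. The argument above then applies to $(y',z')$.
\end{proof}

The following lemma is where the number $28$ is used most closely.

\begin{lem}\label{plane}
Let $E\supseteq F$ be a completed function field with finite residue field, and let $x\in X^\circ(E)$. There is a cubic \'etale $E$-algebra $E^+$ with the following properties.
\begin{enumerate}[(a)]
\item Each factor of $E^+$ has an extension of degree at most two over which there is a vector $v\in H_x\smallsetminus R_x$ with $f(v)=q_x(v)=0$.
\item For each $y\in X(E)$ with $\ell_x(y)\ell_y(x)\neq0$, there is a smooth plane section $C$ over $E$ through $x$ and $y$ such that
\[
y-x\in\Z\,(h-3x)+\mc N .
\]
Here $\mc N$ is the image of the norm $\Pic^0(C_{E^+})\to\Pic^0(C)$.
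\end{enumerate}
\end{lem}

\begin{proof}
In (b), the line $xy$ meets $X$ in three distinct points $x,y,z$. Since $X$ is regular in codimension one, a general plane section through this line is smooth, by Bertini's theorem. So if a vector $v$ as in (a) exists over $E$, we take $E^+=E\times E\times E$, for which the norm is surjective. Assume now that there is no such vector over $E$, and take $E^+=E_3$.

We first show that $R_x=\langle x\rangle$. Otherwise pick $r\in R_x\smallsetminus\langle x\rangle$. By Proposition~\ref{general}(b), the restriction of $T(r,\cdot,\cdot)$ to $H_x$ is not a multiple of $q_x$. So $q_x$ has a zero $w\notin R_x$ over $E$ with $T(r,w,w)\neq0$. By Proposition~\ref{general}(a), $f(w+\lambda r)=f(w)+3\lambda T(r,w,w)$. Solving for $\lambda$ gives a vector as in (a) over $E$, a contradiction.

Thus $q_x$ is nondegenerate of rank $26$ on a complement of $x$ in $H_x$. Its Witt index is at least $9$ by Proposition~\ref{local}(a), and so at least $10$ over an extension of degree at most two. Applying Proposition~\ref{local}(b) to the restriction of $f$ to a totally isotropic subspace proves~(a).

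For (b), rescale $y$ and $f$ so that $f(\alpha x+\beta y)=\alpha\beta(\alpha+\beta)$. Let $W$ be the common kernel of $\ell_x$, $\ell_y$ and $T(x,y,\cdot)$. It has dimension at least $25$ and meets $\langle x,y\rangle$ trivially. For $w\in W$,
\begin{equation}\label{eq:plane}
f(\alpha x+\beta y+\gamma w)=\alpha\beta(\alpha+\beta)+(a\alpha+b\beta)\gamma^2+e\gamma^3,
\end{equation}
where $a=3q_x(w)$, $b=3q_y(w)$ and $e=f(w)$. If $f|_W$ is isotropic, choose $w\neq0$ with $e=0$; then $a\ne0$ by our assumption. If not, choose $w$ with $|e|=1$, by Proposition~\ref{local}(c). In either case we obtain $\max(|a|,|b|,|e|)=1$ after dividing $w$ by a square root of $a$ or $b$, if necessary. This takes place over an extension $E'/E$ of degree at most two. By moving the original vector $w$ slightly in $V\otimes E$, we may assume that the plane section $C$ is smooth, without changing the reduction $\bar C$ of \eqref{eq:plane}.

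The line $\gamma=0$ meets $\bar C$ transversally in $\bar x,\bar y,\bar z$. So $\bar C$ is reduced, these points are smooth, and each geometric component contains one of them. If they lay on three different components, these would be the tangent lines $\beta=0$, $\alpha=0$ and $\alpha+\beta=0$. That would force $\bar a=\bar b=\bar e=0$. Hence two of the points $x,y,z$ reduce to the same component. Let $D\in\Pic^0(C)$ be their difference.

We claim that $D\in\mc N$. Let $\mc C$ be our plane model of $C$ over the valuation ring $O$ of $E'$. Its fibers are geometrically reduced, with geometrically irreducible components, so $\mc P=\Pic_{\mc C/O}$ is a smooth group scheme \cite[8.2/2 and 8.4/2]{BLR}. The class $D$ extends to $\mc P(O)$. Its reduction has degree zero on each component of $\bar C$, so it lies in the identity component of the special fiber. By Lang's theorem on connected groups over finite fields, this reduction is a norm from the cubic extension of the residue field. By Hensel's lemma, $D$ therefore differs from a norm from $E'_3$ by an element of the kernel of reduction. That kernel consists of the points of a one-dimensional formal group. If $\eta$ is an integer of $E'_3$ of trace $1$, then $\mu\mapsto N(\eta\mu)=\mu+\cdots$ is an invertible power series over $O$. So the norm is surjective on the kernel, and $D$ is a norm from $E'_3=E'E_3$ to $E'$. Taking norms down to $E$ gives $2D\in\mc N$. Since $\mc N\supseteq3\Pic^0(C)$, the claim follows.

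Finally, $(y-x)+(z-x)=h-3x$. So modulo $\Z(h-3x)+\mc N$, each difference of two of the points $x,y,z$ equals $\pm(y-x)$. This proves (b).
\end{proof}

\begin{prop}\label{match}
Let $(L_1,L_2,\E)$ be a patching triple for $F$ with $X^\circ(L_1)\neq\emptyset$ and $X^\circ(L_2)\ne\emptyset$. Then $A(L_1)\cap A(L_2)$ contains a point of $X^\circ(\E)$.
\end{prop}

\begin{proof}
Fix $x\in X^\circ(L_1)$, and apply Lemma~\ref{plane} in each factor of $\E$. This gives a cubic \'etale algebra $\E^+/\E$, a quadratic \'etale algebra $\E'/\E^+$, and a vector $v$ over $\E'$ as in part (a) of that lemma. Put
\[
\Delta(y)=T(x,v,y)^2-\ell_x(y)\ell_v(y),\qquad G(y)=\ell_x(y)\,\ell_y(x)\,\Delta(y).
\]
Since $v\notin R_x$, the form $\Delta$ is nonzero on $H_x$. So $G$ is a product of nonzero forms of degree at most two, and it does not vanish identically on $X$. By Lemma~\ref{tangent}, there is an interior point $y$ of $A(L_2)$ with $G(y)\neq0$.

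In each factor, let $C$ be the plane section given by Lemma~\ref{plane}(b). Regard it as an elliptic curve with origin $x$, and let $\omega\in C(\E)$ correspond to $h-3x$. Then
\[
\sigma(u)=\omega-2u,\qquad\sigma^2(u)=4u-\omega,\qquad\sigma^3(u)=3\omega-8u .
\]
In particular $\sigma(u)\equiv u+\omega$ modulo $\mc N$. Since $y\in\Z\omega+\mc N$, there are $Q\in C(\E^+)$ and an exponent $n\in\{0,1,2\}$, depending on the factor, such that
\begin{equation}\label{eq:norm}
\sigma^n(y)=\omega-N(Q).
\end{equation}
Put $u=\sigma^3(x)$, $P=\sigma^2(Q)$ and $z=\sigma^{n+3}(y)$.

As $\sigma$ is \'etale, we can move $Q$ slightly and preserve \eqref{eq:norm} by moving $y$ on $C$ inside $A(L_2)$. The curve $C$ meets $X^\circ$, and $G$ does not vanish on it. So we may assume that:
\begin{itemize}
\item $G(Q)\neq0$, and neither $Q$ nor $\sigma(Q)$ is a flex;
\item $\sigma(Q)$, $P$ and $z$ lie in $X^\circ$;
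\item the triple of conjugates of $P$ lies in the open set of Lemma~\ref{twisted} for $u$.
\end{itemize}
Choose a generator of $\E^+$ whose characteristic polynomial $c$ lies in $L_1[s]$ and makes $(c,u,P)$ nondegenerate. Then $L^+=L_1[s]/(c)$ approximates $\E^+$. By Lemma~\ref{twisted},
\begin{equation}\label{eq:phi}
\Phi_c(u,P)=u+2N(P)-2\omega=8N(Q)-5\omega=\sigma^3\bigl(\omega-N(Q)\bigr)=z .
\end{equation}

We claim that $P\in A(L^+)$. Let $\E''=\E'[\sqrt{\Delta(Q)}]$, and choose $L^+\subseteq L'\subseteq L''$ approximating $\E^+\subseteq\E'\subseteq\E''$. Let $Q'\in X(\E'')$ be close to $Q$. Then $G(Q')\neq0$, and $\Delta(Q')$ is a square. So the polynomial
\[
\ell_{v+\lambda x}(Q')=\ell_v(Q')+2\lambda\,T(x,v,Q')+\lambda^2\ell_x(Q')
\]
has two distinct roots $\lambda$ in each factor of $\E''$. The restriction of $\ell_{v+\lambda x}$ to $H_x$ is $\ell_v+2\lambda T(x,v,\cdot)$, which vanishes for at most one $\lambda$. Choose a root for which it does not vanish, and put $w=v+\lambda x$. Then $w$ is a smooth point of $X$, with $w\in H_x$ and $H_w\neq H_x$. Also $Q'\in H_w$, and $H_{Q'}\neq H_w$ because $\ell_w(x)=q_x(w)=0$ while $\ell_{Q'}(x)\neq0$. Two applications of Lemma~\ref{tangent} give $Q'\in A(L'')$. Thus $Q$ is an interior point of $A(L'')$. By Lemma~\ref{quadratic} and \eqref{eq:sigma}, $\sigma(Q)$ is an interior point of $A(L')$. A second application gives $P\in A(L^+)$, as claimed.

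By Lemma~\ref{tangent} we have $u\in A(L_1)$ and $z\in A(L_2)$. Since $\Phi_c$ is defined over $L_1$ and continuous at $(u,P)$, equation \eqref{eq:phi} shows that $z\in A(L_1)$ as well.
\end{proof}

\section{Cubic forms in 28 variables}\label{sec:main}

It remains to pass from the approximate match of Proposition~\ref{match} to an exact one.

\begin{thm}\label{main}
Let $F$ be a finite extension of $\Q_p(t)$ or of $\Frac(\Z_p[[t]])$. Then every cubic form over $F$ in at least $28$ variables has a nontrivial zero.
\end{thm}

\begin{proof}
Suppose that $f$ is an anisotropic cubic form over $F$ in $28$ variables, and use the notation of Sections~\ref{sec:geom} and~\ref{sec:approx}.

Let $E$ be a factor of one of the algebras $F\otimes_{F_0}\wh{\mc M}_\xi$ or $F\otimes_{F_0}\mc E$ in Proposition~\ref{cover}. Then $E$ is a completed function field, or a complete discretely valued field whose residue field is a non-archimedean local field. By Proposition~\ref{local}(a) or by \cite{Spr}, $X$ has a point $v$ over $E$. If $v$ is singular, choose $w$ with $T(v,w,w)\neq0$. Then $f(w+\lambda v)=f(w)+3\lambda T(v,w,w)$ has a simple root, which gives a smooth point. In either case $X^\circ(E)\neq\emptyset$.

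Propositions~\ref{cover} and~\ref{match} now give a patching triple $(L_1,L_2,\E)$ and a point $z\in X^\circ(\E)$ in $A(L_1)\cap A(L_2)$. By Proposition~\ref{general}(c), there is $a\in(V\otimes\E)^4$ such that $z'=\psi(z;a)$ is a smooth point of $\wh X$ and $\psi(z;\cdot)$ is submersive at $a$. Choose a linear map $\pi\colon V\otimes\E\to\E^{27}$ that is bijective on $H_{z'}$. Then $\pi$ is injective on a neighborhood of $z'$ in $\wh X(\E)$.

Apply Lemma~\ref{cartan} to $g=\pi\circ\psi$ and to vectors $x_i\in\wh X(L_i)$ close to $z$. We obtain $a_i\in(V\otimes L_i)^4$ such that the two vectors $\psi(x_i;a_i)$ lie in that neighborhood and have the same image under $\pi$. Hence
\[
\psi(x_1;a_1)=\psi(x_2;a_2).
\]
This vector is a nontrivial zero of $f$ with coordinates in $L_1\cap L_2=F$, a contradiction.
\end{proof}

\begin{cor}\label{cor}
If $F$ is as in Theorem~\ref{thmlocal} or Theorem~\ref{thmcurve}, then $u_3(F)=27$.
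\end{cor}

\begin{proof}
For Theorem~\ref{thmcurve} the upper bound is Theorem~\ref{main}. Let $R$ be as in Theorem~\ref{thmlocal}. It has the Artin approximation property \cite{Pop}: solutions of polynomial equations over $R$ in the completion $\wh R$ are limits of solutions in $R$. In particular $\wh R$ is a domain, and by Cohen's structure theorem it is finite over $\Z_p[[t]]$. So a cubic form over $R$ in $28$ variables has a nontrivial zero over $\wh R$, and hence over $R$.

In both cases $F$ has a valuation with value group $\Z^2$ and finite residue field $\kappa$, obtained by composing two discrete valuations. Let the values of $\pi_1,\pi_2\in F$ generate this group, and let $g$ lift the norm form of the cubic extension of $\kappa$. The direct sum of the nine forms $\pi_1^i\pi_2^jg$, for $0\le i,j\le2$, is anisotropic and has $27$ variables.
\end{proof}

The need for the twisted cubic can be seen over a finite field. On the surface $x_1x_2x_3=x_0^3$ over $\mathbb F_q$, with $q\equiv1\pmod3$, the cubic character of $x_1/x_2$ is constant along rational curves in the smooth locus. So tangent constructions that stay in the smooth locus cannot change it. A twist of this surface occurs as a reduction when one variable is added to the anisotropic form in the proof above. Lemma~\ref{plane}(b) expresses a discrepancy of this kind as a norm, and $\Phi$ removes it.

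\begin{rem}
The patching in Section~\ref{sec:patch} is specific to curves, and we make no claim about $\Q_p(t_1,\dots,t_m)$ for $m\ge2$. Characteristic zero is used throughout Section~\ref{sec:geom}, so the field $\mathbb F_q((x,y))$ is not covered either.
\end{rem}

\end{document}
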